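\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mc}{\mathcal}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}

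\begin{document}

\title[Word spheres of higher rank lattices]{Equidistribution of word spheres of higher rank lattices in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the cocompact lattices of $\SL_p(\R)$ that come from division algebras of odd prime degree $p$, we show that spheres in any Cayley graph equidistribute along every infinite orbit in $\SL_p(\R)/\Lambda$, for any lattice $\Lambda$. No Ces\`aro average is needed. This follows from a criterion for subgroups of higher rank lattices which uses neither negative curvature nor a combing, and which also applies to $\SL_d(\Z)$ with large generating sets and generic starting points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $S$, and let $B_n$ and $S_n$ be the ball and the sphere of radius $n$ in its Cayley graph. When $\Gamma$ acts on a space $X$, one would like to understand the averages
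\begin{equation}\label{E:average}
\frac{1}{\# S_n}\sum_{|w|=n} f(w^{-1}x).
\end{equation}
The problem goes back to Arnold--Krylov \cite{AK}. For almost every $x$ it was treated by Nevo--Stein \cite{NS} for free groups, and, after a Ces\`aro average in $n$, by Bufetov--Khristoforov--Klimenko \cite{BKK} and Pollicott--Sharp \cite{PS} for hyperbolic groups.

On a finite volume homogeneous space $X=G/\Lambda$ one can ask about \emph{every} $x$. Benoist--Quint \cite{BQ} proved Ces\`aro equidistribution of Zariski dense random walks along all infinite orbits, and B\'enard--He \cite{BH} removed the Ces\`aro average when $G$ is simple. Gekhtman--Taylor--Tiozzo \cite{GTT} obtained Ces\`aro equidistribution of the averages \eqref{E:average} for hyperbolic groups, and for other groups with a thick geodesic combing. The combing describes spheres by a finite automaton, and this reduces the problem to random walks.

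\smallskip
No such description is known for lattices in simple Lie groups of higher rank. Their orbits equidistribute when ordered by a matrix norm \cite{GW}, because the sum can then be compared with an integral over $G$. A word ball admits no comparison of this kind, and as far as we know the averages \eqref{E:average} have not been understood at every point for any such lattice. Our main result does this for a family of unbounded rank and for all generating sets.

Let $p$ be an odd prime and let $\mc D$ be a central division algebra of degree $p$ over $\Q$. The elements of reduced norm one in an order of $\mc D$ form a cocompact lattice $\Gamma_{\mc D}<\SL_p(\R)$.

\begin{theorem}\label{th:main}
Let $\Gamma$ be $\Gamma_{\mc D}$, or any finitely generated Zariski dense subgroup of it, and let $S$ be any finite symmetric generating set of $\Gamma$. Let $\Lambda<\SL_p(\R)$ be any lattice, and let $\nu$ be the Haar probability measure on $X=\SL_p(\R)/\Lambda$. Then for every $x\in X$, either $\Gamma x$ is finite, or
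\begin{equation}\label{E:main}
\frac{1}{\# S_n}\sum_{|w|=n} f(w^{-1}x)\to\int_X f\,d\nu
\end{equation}
for all bounded continuous $f\colon X\to\R$.
\end{theorem}

The theorem is a case of a general criterion. From now on $G$ is a connected, absolutely simple real Lie group with trivial center and real rank at least $2$, the subgroup $\Lambda<G$ is a lattice, and $X=G/\Lambda$. The group $\Gamma<G$ is finitely generated, Zariski dense, and contained in some lattice of $G$, which need not be related to $\Lambda$. Let $\beta_n$ be the uniform probability measure on $B_n$.

We say that $(\Gamma,S)$ has a \emph{growth gap} if there are $C,c>0$ such that
$$\beta_n(g\Delta)\le Ce^{-cn}$$
for all $n$, all $g\in\Gamma$, and all subgroups $\Delta<\Gamma$ that are not Zariski dense. (See \cite{SY} for related notions.) Two points $g\Lambda$ and $g'\Lambda$ are \emph{commensurable} if $g^{-1}g'$ lies in the commensurator $\Comm(\Lambda)$. We write $\Gamma(x)$ for the subgroup of those $\gamma\in\Gamma$ for which $\gamma x$ is commensurable with $x$.

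\begin{theorem}\label{th:general}
Suppose that $(\Gamma,S)$ has a growth gap. Let $x\in X$ be such that $\Gamma(x)$ has $R^{o(1)}$ elements of norm at most $R$, as $R\to\infty$. Then \eqref{E:main} holds for all bounded continuous $f$, and so does its analogue for balls.
\end{theorem}

The group $\Gamma(x)$ is trivial for $x$ outside a countable union of proper submanifolds. Here is a second application.

\begin{corollary}\label{C:SL}
Let $d\ge3$, $\Gamma=\SL_d(\Z)$ and $S=\{\gamma:\|\gamma^{\pm1}\|\le R\}$, where $\|\cdot\|$ is the operator norm and $R$ is large in terms of $d$. Let $x$ be a unimodular lattice in $\R^d$ whose $\Q$--span is preserved by no element of $\Gamma$ other than $\pm1$. Then $S_nx$ equidistributes in $\SL_d(\R)/\SL_d(\Z)$.
\end{corollary}

Most of the work goes into the following statement about the diagonal action on $X^N$. Its point is that the bound does not depend on $N$.

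\begin{theorem}\label{th:L2}
Suppose that $(\Gamma,S)$ has a growth gap. There is a constant $L$ with the following property. Let $N\ge1$, and let the coordinates of $y\in X^N$ be pairwise incommensurable points with infinite $\Gamma$--orbits. Then the sequence $\beta_n*\delta_y$ is tight, and each of its limit points has a density of norm at most $L$ in $L^2(\nu^{\otimes N})$.
\end{theorem}

Balls do not satisfy a convolution identity, but they satisfy an inequality $\beta_{n+l}\le e^{o(l)}\beta_l*\beta_n$. We show that this suffices for Theorem \ref{th:L2}. The scheme, full dimension followed by a spectral gap, is that of \cite{BFLM,BH}. The theorems of \cite{BH} do not apply, since there is no fixed random walk and the diagonal is not Zariski dense in $G^N$. Intermediate subgroups therefore have to be excluded, as in the work of Lindenstrauss--Mohammadi--Yang \cite{LMY} on unipotent flows in products of $\SL_2$.

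An inequality between measures cannot identify the limit, because any subset of $B_n$ of positive density obeys the same upper bounds. What distinguishes $B_{n+k}$ is that it is a union of relatively few translates of $B_k$. We cut it into pieces whose descriptions are exponentially shorter than their cardinalities. By Theorem \ref{th:L2}, the points of $X$ indexed by a piece behave like independent ones as far as rare events are concerned, and independent points are uncorrelated with all sets of short description at once.

\smallskip
We verify the growth gap only in the two cases above. Also, when $\Gamma(x)$ is large and $\Gamma x$ is infinite, we obtain only that the limit measures have $L^2$ densities.

\begin{question}
Does \eqref{E:main} hold along every infinite orbit, for every pair $(\Gamma,S)$ as above?
\end{question}

\section{Word balls with a growth gap}\label{sec:balls}

Until Section \ref{sec:examples} we assume that $(\Gamma,S)$ has a growth gap. The letters $C$ and $c$ denote large and small positive constants. We view $G$ inside $\GL(\g)$, put $D=\dim\g$, and use the Euclidean norm on $\g$ given by a Cartan involution, with maximal compact subgroup $K$. Thus $\|g\|=\|g^{-1}\|$. Fix $C_0$ with $\|s\|\le e^{C_0}$ for $s\in S$. By discreteness,
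\begin{equation}\label{E:discrete}
\#\{\gamma\in\Gamma:\|g\gamma\|\le R\}\le CR^C\qquad(g\in G,\ R\ge1).
\end{equation}
The space $X$ carries the quotient of the right invariant Riemannian metric. We set $\hgt(x)=\min\{\|g\|:x=g\Lambda\}$. The injectivity radius at $x$ is at least $c/\hgt(x)$.

\subsubsection*{Arithmeticity and property (T)}
By Margulis \cite{Ma}, for each lattice $\Lambda<G$ there are a number field $\Bbbk\subset\R$, with ring of integers $\mc O$, and a basis of $\g$ with the following properties. The group $G$ is defined over $\Bbbk$ and its other Galois conjugates are compact. The lattice $\Lambda$ is commensurable with $G\cap\GL_D(\mc O)$, and $\Comm(\Lambda)=G\cap\GL_D(\Bbbk)$. If $\Lambda$ is not cocompact, then $\Bbbk=\Q$. We will use \emph{Liouville's inequality}: a fixed integer polynomial in the entries of elements of $\Lambda$ of norm at most $R$ is either zero or at least $cR^{-C}$ in absolute value.

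By \cite{Co,CHH}, there are constants $m,C,c$ depending only on $G$ such that, for every unitary representation $\pi$ of $G$ without invariant vectors, $\pi^{\otimes m}$ embeds in a multiple of the regular representation, and
\begin{equation}\label{E:decay}
|\langle\pi(g)v,v'\rangle|\le C\|g\|^{-c}\|v\|\|v'\|\qquad\text{for $K$--invariant }v,v'.
\end{equation}

\subsubsection*{Non-concentration}
Since $\#B_n$ is submultiplicative, Fekete's lemma gives
\begin{equation}\label{E:fekete}
\beta_n\le e^{o(n)}\beta_l*\beta_{n-l}\qquad(0\le l\le n).
\end{equation}

\begin{lemma}\label{L:nonconc}
Let $\rho$ be an irreducible subrepresentation of a tensor power of $\g$. There is $\kappa>0$ such that, uniformly in $r>0$ and in unit vectors $v$,
$$\beta_l\{a:\|\rho(a)v\|\le r\|\rho(a)\|\}\le e^{o(l)}(r^\kappa+e^{-\kappa l}).$$
\end{lemma}

\begin{proof}
We first show that $\beta_n(V)\le Ce^{-cn}$ for proper subvarieties $V$ of the complexification of $G$, with constants depending only on the degree of $V$. We argue by induction on $\dim V$ and may take $V$ irreducible. By \eqref{E:fekete} with $l=\lfloor n/2\rfloor$ and Cauchy--Schwarz,
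$$\beta_n(V)^2\le e^{o(n)}\iint\beta_{n-l}(a^{-1}V\cap a'^{-1}V)\,d\beta_l(a)\,d\beta_l(a').$$
The stabilizer of $V$ is not Zariski dense, so the pairs with $a^{-1}V=a'^{-1}V$ have exponentially small measure. For the other pairs the intersection has smaller dimension and bounded degree.

Next, let $P$ be a polynomial function on $G$ of bounded degree and of norm one. Consider the $b\in B_m$ with $|P(b)|\le e^{-Cm}$. For large $C$, Cramer's rule and Liouville's inequality show that the evaluations at these $b$ do not span the dual of the space of polynomials. So these $b$ lie in a proper subvariety of bounded degree, and they have measure at most $Ce^{-cm}$. By irreducibility and compactness, this applies uniformly to $P(b)=\langle v',\rho(b)v\rangle$ for unit vectors $v,v'$.

Finally, write $a=a'b$ with $a'\in B_{l-m}$ and $b\in B_m$. If $v'$ is the unit vector most expanded by $\rho(a')$, then $\|\rho(a)v\|\ge e^{-Cm}\|\rho(a)\|\,|\langle v',\rho(b)v\rangle|$. Apply \eqref{E:fekete} with $m=\min(l,\lfloor c\log(1/r)\rfloor)$.
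\end{proof}

The next lemma replaces the Markov property. It is a variant of Quint's construction of generic products \cite{Q}.

\begin{lemma}\label{L:sub}
We have $Q_l:=\sup_n\#B_l\,\#B_n/\#B_{n+l}=e^{o(l)}$. Moreover, for all $n$ and $l$,
\begin{equation}\label{E:sub}
\beta_{n+l}\le Q_l\,\beta_l*\beta_n\qquad\text{and}\qquad\beta_{n+l}\le Q_l\,\beta_n*\beta_l.
\end{equation}
\end{lemma}

\begin{proof}
The inequalities hold because $B_{n+l}=B_lB_n=B_nB_l$. To bound $Q_l$, write $g=k(g)e^{\sigma(g)}u(g)$ for the Iwasawa decomposition and $\mu(g)$ for the Cartan projection. Apply Lemma \ref{L:nonconc} to the representations generated by the top exterior powers of the nilradicals of the maximal parabolic subalgebras. Their highest weights form a basis of the dual of the Cartan subspace. So for $\eps>0$, large $l$ and any $\gamma\in B_n$, at least half of the $a\in B_l$ are such that $g=ak(\gamma)$ satisfies $|\sigma(g)-\mu(g)|\le\eps l$.

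For such a pair, $q=e^{\sigma(g)}u(g)$ is upper triangular in an orthonormal basis of restricted weight vectors ordered by $\mu(g)$, and $q_{ii}$ is within a factor $e^{C\eps l}$ of the $i$th singular value of $q$. The minor $q_{11}\cdots q_{i-1,i-1}q_{ij}$ is at most the product of the first $i$ singular values. Hence $|q_{ij}|\le e^{C\eps l}q_{ii}$, that is, $\|u(g)\|\le e^{C\eps l}$. Now
$$a=k(a\gamma)\,e^{\sigma(g)}u(g)\,k(\gamma)^{-1}\qquad\text{and}\qquad|\sigma(g)|\le Cl.$$
By \eqref{E:discrete}, a given product $a\gamma$ arises from at most $e^{C\eps l}$ such pairs.
\end{proof}

\begin{lemma}\label{L:gap}
For each small $s>0$ there is $c>0$ such that, for large $l$,
\begin{equation}\label{E:contract}
\int\|a\cdot v\|^{-s}\,d\beta_l(a)\le e^{-cl}\|v\|^{-s}
\end{equation}
for all nonzero decomposable $v\in\bigwedge^i\g$ with $0<i<D$. There is also $c>0$ such that, for large $l$, we have $\|\pi(\beta_l)\|\le e^{-cl}$ for all unitary representations $\pi$ of $G$ without invariant vectors.
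\end{lemma}

\begin{proof}
No such $v$ is invariant, so by compactness $v$ has a component of norm at least $c\|v\|$ in a nontrivial irreducible summand. By Lemma \ref{L:nonconc} and \eqref{E:discrete}, we have $\|a\cdot v\|\ge e^{cl}\|v\|$ outside a set of measure $e^{-cl}$. We always have $\|a\cdot v\|\ge e^{-Cl}\|v\|$, and \eqref{E:contract} follows.

The Schur test with the function $\gamma\mapsto\|\Ad(\gamma)v\|^{-s}$ now shows that the symmetric measure $\beta_l$ has norm at most $e^{-cl}$ on $\ell^2(\Gamma)$. As in \cite{Ne}, Jensen's inequality gives $\|\pi(\beta_l)\|^{2m}\le\|(\pi\otimes\bar\pi)^{\otimes m}(\beta_l)\|\le e^{-cl}$.
\end{proof}

\begin{lemma}\label{L:two}
There are $s_0,C>0$ such that, for all $x\ne x'$ in $X$,
$$\limsup_{n\to\infty}\int\big(\hgt(\gamma x)^{s_0}+d(\gamma x,\gamma x')^{-s_0}\big)\,d\beta_n(\gamma)<C.$$
\end{lemma}

\begin{proof}
We follow Eskin--Margulis \cite{EM}. Suppose first that $X$ is not compact, so that $\Lambda$ preserves a lattice $\g_\Z\subset\g$. Let $\alpha_i(g\Lambda)$ be the largest inverse covolume of a rank $i$ subgroup of $\Ad(g)\g_\Z$. The argument of \cite[Lemma 5.7]{EMM} turns \eqref{E:contract} into
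$$\int\alpha_i(ax)^s\,d\beta_l(a)\le e^{-cl}\alpha_i(x)^s+C_l\max_{j\ge1}\big(\alpha_{i+j}(x)\alpha_{i-j}(x)\big)^{s/2}.$$
So for $\eps$ small in terms of $l$, the function $\phi=\sum_i\eps^{i(D-i)}\alpha_i^s$ satisfies $\int\phi(ax)\,d\beta_l(a)\le2e^{-cl}\phi(x)+C$. By reduction theory, $\hgt^{s_0}\le C_l\phi$ for a small $s_0$ independent of $l$. If $X$ is compact, take $\phi=1$.

Let $\psi(x,x')=\|v\|^{-s_0}$, where $v$ is the shortest vector with $x'=\exp(v)x$, and let $\psi=1$ if there is no such vector of norm at most one. If $d(ax,ax')\le c_l/\hgt(x)$ and $a\in B_l$, then the shortest vector for $(ax,ax')$ is $\Ad(a)v$. Hence
$$\int\psi(ax,ax')\,d\beta_l(a)\le e^{-cl}\psi(x,x')+C_l\phi(x).$$
Fix a large $l$, and then a large $C'$. The function $\Psi=\psi+C'\phi$ satisfies $Q_l\int\Psi(a\,\cdot)\,d\beta_l(a)\le\Psi/2+C$, and we conclude by iterating \eqref{E:sub}.
\end{proof}

\begin{lemma}\label{L:comm}
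If $\Gamma x$ is infinite, then $\Gamma(x)$ is not Zariski dense.
\end{lemma}

\begin{proof}
After conjugating $\Lambda$ we may assume that $x$ is the identity coset. Suppose that $\Delta=\Gamma\cap\Comm(\Lambda)$ is Zariski dense, and let $\Bbbk_0$ be the field of a lattice containing $\Gamma$. By Burnside's theorem $\Delta$ spans $M_D(\Bbbk_0)$ over $\Bbbk_0$. So $\Q[\Delta]$ is a central simple algebra of degree $D$ over a subfield of $\Bbbk_0$, and this subfield contains the traces of $\Delta$. If it were a proper subfield, then another embedding of $\Bbbk_0$ would fix these traces, and the absolutely irreducible group $\Delta$ would be bounded. Hence $\Q[\Delta]=M_D(\Bbbk_0)\supset\Gamma$.

It follows that $\Gamma$ has entries in $\Bbbk$ in the basis attached to $\Lambda$. The denominators are bounded, because $\Z[\Gamma]$ is a finitely generated abelian group. So $\Gamma\cap\Lambda$ has finite index in $\Gamma$.
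\end{proof}

\section{Entropy of large subsets of balls}\label{sec:entropy}

Fix $y=(y_1,\dots,y_N)$ as in Theorem \ref{th:L2}, and write $y_i=g_i\Lambda$. The height of a point of $X^N$ is the largest height of its coordinates. We identify $\g^N$ with $\g\otimes\R^N$. In this section and the next two we prove the following.

\begin{proposition}\label{P:full}
For each $\eps>0$ there is $c>0$ such that, for all small $\delta$ and all $n$ large in terms of $\delta$, every $\gamma\in B_n$ outside a set of measure $\delta^c$ satisfies
$$\hgt(\gamma y)\le\delta^{-\eps}\qquad\text{and}\qquad\beta_n\{\gamma':d(\gamma'y,\gamma y)\le\delta\}\le\delta^{ND-\eps}.$$
\end{proposition}

\subsubsection*{Asymptotic conventions}
We work along a sequence $T\to\infty$, pass to subsequences freely, and put $\delta=e^{-T}$. We write $A\lesssim B$ for $A\le e^{o(T)}B$, and $A\approx B$ if also $B\lesssim A$. \emph{With high probability} means with probability tending to one.

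Let $\mc Z_R$ be the set of elements of $G$ that are proportional to a matrix over $\mc O$ whose entries have all their conjugates bounded by $e^R$. Each of them conjugates a subgroup of $\Lambda$ of index at most $e^{CR}$ into $\Lambda$, namely a congruence subgroup. Hence $\mc Z_R\subset\Comm(\Lambda)$ and
\begin{equation}\label{E:hecke}
\#(\Lambda\mc Z_R\Lambda/\Lambda)\le e^{CR}\qquad(R\ge1).
\end{equation}
Choose a rapidly increasing function $n_0$ such that the integral in Lemma \ref{L:two} is less than $C$ for $n\ge n_0(R)$, for all distinct $x,x'$ in the finite set $\bigcup_i(B_Ry_i\cup g_i\Lambda\mc Z_R\Lambda/\Lambda)$.

A random element $\gamma\in B_n$, where $n=n(T)$, is \emph{admissible} if its law is $\lesssim\beta_n$, and if for every $C$ we eventually have $n\ge n_0(CT)$. A \emph{refinement} of $\gamma$ is a random element whose law is $\lesssim$ that of $\gamma$. For example, we may condition on an event of probability $\gtrsim1$.

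For each $m$, fix a factorization of every element of $B_m$ as a product of an element of $B_1$ and one of $B_{m-1}$. For rational $u\ge0$, removing $\lfloor uT\rfloor$ letters from the left of $\gamma$ in this way gives an element $\gamma_u$. We put
$$Y_u=\gamma_uy,\qquad\gamma_u=a_{u,u'}\gamma_{u'}\quad(u<u').$$
By Lemma \ref{L:sub}, the law of $(a_{u,u'},\gamma_{u'})$ is $\lesssim$ the product of the uniform measures on the two balls. In particular each $\gamma_u$ is admissible.

We always refine $\gamma$ so that two conditions hold. First, $\hgt(Y_u)\lesssim1$ for each $u$, which is true with high probability by Lemma \ref{L:two}. Second, each $a_{u,u'}$ has a deterministic Cartan projection up to a bounded error. This costs a power of $T$ for each pair $(u,u')$, and a diagonal argument handles all pairs. The singular values of $\Ad(a_{u,u'}^{-1})$ are then $\approx\delta^{-\chi_i}$ for constants $\chi_1\ge\dots\ge\chi_D$, and by \eqref{E:discrete}
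\begin{equation}\label{E:chi}
\chi_{D+1-i}=-\chi_i,\qquad c_0(u'-u)\le\chi_1\le C_0(u'-u),
\end{equation}
where $c_0>0$ depends only on $(\Gamma,S)$.

For a point $Y$ of $X^N$ or of a Euclidean space, $[Y]_t$ denotes its cell in a partition into roughly round pieces of diameter $\approx\delta^t$. We write $\HH$ and $\II$ for the limits of Shannon entropy and mutual information divided by $T$. If one variable determines another up to $\lesssim1$ choices, then the conditional entropy $\HH$ vanishes, so the choice of partitions does not matter. Note that $\II(a_{u,u'};\gamma_{u'})=0$.

\subsubsection*{Generic subspaces}
Fix $u<u'$, and let $a=a_{u,u'}\in B_l$ and $\gamma'=\gamma_{u'}$. Suppose that $\chi_i>\chi_{i+1}$. Let $F(a)\subset\g$ be the span of the $i$ longest axes of the image of the unit ball under $\Ad(a^{-1})$. It lies in a flag variety $\mc F=G\cdot F^0$, where $F^0$ is a sum of restricted weight spaces that is invariant under a minimal parabolic subgroup. Below, $\ba=(a_1,\dots,a_k)$ ranges over tuples in $B_l$ with the same Cartan projection as $a$ up to a bounded error, and $F(\ba)=(F(a_j))_j\in\mc F^k$.

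\begin{lemma}\label{L:generic}
Let $P$ be a form of fixed multidegree in the Pl\"ucker coordinates on $\mc F^k$, evaluated at unit vectors, with $\sup|P|=1$. There is $\kappa>0$ such that, uniformly in $P$,
$$\beta_l^{\otimes k}\{\ba:|P(F(\ba))|\le r\}\lesssim r^\kappa\qquad\text{for }r\ge\delta^{\chi_i-\chi_{i+1}}.$$
\end{lemma}

\begin{proof}
Let $k=1$, and let $\xi_F$ be the unit Pl\"ucker vector of $F$. Then $P(F)=\langle v,\xi_F^{\otimes m}\rangle$ for a vector $v$ in the span of the $\xi_F^{\otimes m}$. This span is generated by a highest weight line, so it is an irreducible representation $\rho$. The longest axis for $\rho(a^{-1})$ is $\xi_{F(a)}^{\otimes m}$, and the others are shorter by a factor $\lesssim\delta^{\chi_i-\chi_{i+1}}$. So $|P(F(a))|\le r$ implies $\|\rho^*(a)v\|\lesssim r\|\rho^*(a)\|$ for the dual representation $\rho^*$, and Lemma \ref{L:nonconc} applies.

For $k>1$, view $P$ as a form in the last variable. By induction, one of its coefficients is at least $\sqrt r$ outside a set of measure $\lesssim r^{\kappa/2}$. Now apply the case $k=1$.
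\end{proof}

We call a random pair $(\gamma',\ba)$ \emph{nearly independent} if, outside an event of probability $o(1)$, its law is $\lesssim$ the product of the uniform measures. Then $\II(\ba;\gamma')=0$. This property survives conditioning on an event of probability bounded below. It also survives adding finitely many copies of $\ba$ that are conditionally independent given $\gamma'$, because $\PP(\ba\mid\gamma')\lesssim\beta_l^{\otimes k}(\ba)$ with high probability.

A \emph{derived subspace} is an expression $E$ built by sums and intersections from the subspaces $F(a_j)$, for $\ba$ and finitely many such copies. On a Zariski open set, all its subexpressions have constant dimension and vary regularly. By Lemma \ref{L:generic} and the \L ojasiewicz inequality, any continuous semialgebraic function on a nonempty Zariski open subset of $\mc F^k$ is $\lesssim1$ at $F(\ba)$ with high probability. In particular, derived subspaces have their generic dimensions and the nonzero angles between them are $\gtrsim1$.

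The next two lemmas are entropy versions of the subcritical projection and multislicing estimates of B\'enard--He \cite{BH}.

\begin{lemma}\label{L:proj}
Let $(\gamma',\ba)$ be nearly independent, and let $s>0$. Let $Z$ and $v\in\g^N$ be functions of $\gamma'$, with $\|v\|\lesssim1$. Then every derived subspace $E$ satisfies
$$e(E):=\HH([v\bmod E^N]_s\mid Z,\ba)-\frac{\codim E}{D}\,\HH([v]_s\mid Z)\ge0.$$
Those with $e(E)=0$ are closed under sums and intersections.
\end{lemma}

\begin{proof}
Here $\ba$ includes all the copies involved in $E$. By near independence, conditioning on further copies does not change $e(E)$, and $e(0)=e(\g)=0$. Up to $\lesssim1$ choices, the cells of $v$ modulo $E^N$ and modulo $E'^N$ together determine its cell modulo $(E\cap E')^N$, and each of them determines its cell modulo $(E+E')^N$. Submodularity of entropy gives
\begin{equation}\label{E:submod}
e(E\cap E')+e(E+E')\le e(E)+e(E').
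\end{equation}
Suppose that $e_0=\inf e$ is negative. Let $j$ be the largest dimension in which the infimum of $e$ equals $e_0$, so that $0<j<D$. Take $E$ of dimension $j$ with $e(E)\le e_0+\eps$, and let $E'$ be the same expression in new copies. Then $\dim(E+E')>j$, because $E$ is an equivariant function on $\mc F^k$ and $\g$ is irreducible. By \eqref{E:submod}, $e(E+E')\le e_0+2\eps$. As $\eps\to0$ this contradicts the choice of $j$. So $e\ge0$, and the last claim follows from \eqref{E:submod}.
\end{proof}

If $Z=[Y]_t$, we choose a point $z$ in the cell $Z$ and write $Y=\exp(\delta^tv)z$ with $\|v\|\lesssim1$. We call $v$ the \emph{coordinate} of $Y$ in $Z$.

\begin{lemma}\label{L:interp}
Let $\zeta$ be a function of $\gamma_{u'}$, let $t\ge4\chi_1$, and put $t_i=t-\chi_i$. Then
\begin{equation}\label{E:interp}
\HH([Y_u]_t\mid a,\zeta)\ge\frac1D\sum_{i=1}^D\HH([Y_{u'}]_{t_i}\mid\zeta).
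\end{equation}
Suppose that $\zeta$ is trivial, that equality holds, and that $\chi_i>\chi_{i+1}$. Then $e(F(a))=0$ in Lemma \ref{L:proj}, where $Z=[Y_{u'}]_{t_i}$, $s=\chi_i-\chi_{i+1}$, and $v$ is the coordinate of $Y_{u'}$ in $Z$.
\end{lemma}

\begin{proof}
Put $Z_i=[Y_{u'}]_{t_i}$, and write $Y_{u'}=\exp(x)z$ with $z$ a chosen point of $Z_1$. Let $x^1,\dots,x^D\in\R^N$ be the components of $x$ along the axes of $\Ad(a^{-1})$. Let $\mc P_i$ consist of $Z_1$ and the cells $[x^j]_{\min(t_i,t_j)}$ for all $j$.

The nonlinear terms in the Baker--Campbell--Hausdorff formula are $\lesssim\delta^{2t_1}\le\delta^{t_D}$. So, given $a$ and up to $\lesssim1$ choices, the following hold. The variables $\mc P_D$ and $[Y_u]_t$ determine each other. The cell $Z_i$ determines $\mc P_i$. The variable $\mc P_{i+1}$ determines $x$ modulo the first $i$ axes at scale $\delta^{t_{i+1}}$. Hence, by Lemma \ref{L:proj},
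$$\HH(\mc P_{i+1}\mid\mc P_i,a,\zeta)\ge\HH(\mc P_{i+1}\mid Z_i,a,\zeta)\ge\Big(1-\frac iD\Big)\HH(Z_{i+1}\mid Z_i,\zeta),$$
with a surplus of at least $e(F(a))$ if $\chi_i>\chi_{i+1}$. We also have $\HH(\mc P_1\mid a,\zeta)=\HH(Z_1\mid\zeta)$. Summing gives both claims.
\end{proof}

\subsubsection*{Elements of minimal entropy}
Let $\alpha$ be the infimum of $\HH([Y_0]_1)$ over all admissible elements and all sequences $T$. Replacing $T$ by $tT$, we see that
\begin{equation}\label{E:lower}
\HH([Y_u]_t)\ge\alpha t
\end{equation}
for every admissible element and all $u$ and $t$. Our goal is to prove that $\alpha=ND$.

\begin{proposition}\label{P:steady}
There is an admissible element all of whose refinements satisfy
$$\HH([Y_u]_t)=\alpha t\qquad\text{and}\qquad\HH([Y_1]_t\mid a_{1,2})=\alpha t$$
for all rational $u\in[0,2]$ and all $0<t\le3C_0$.
\end{proposition}

\begin{proof}
The infimum is attained, by a diagonal argument. For each $\eps>0$, Markov's inequality shows that the cells $[Y_0]_1$ of probability at least $\delta^{\alpha+\eps}$ have total probability bounded below. So after refining, $[Y_0]_1$ takes $\lesssim\delta^{-\alpha}$ values. Then for every refinement the function $\varphi(u,t)=\HH([Y_u]_t)-\alpha t$ vanishes at $(0,1)$. It is nonnegative and Lipschitz in $t$.

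Suppose that $\varphi(u,t)=0$ and $t\ge4C_0\eps$. Since $\sum\chi_i=0$, Lemma \ref{L:interp} shows that $\varphi$ vanishes at both points $(u+\eps,t\pm\chi_1)$, where $c_0\eps\le\chi_1\le C_0\eps$. We can therefore move a zero towards any given scale, and then keep it within $C_0\eps$ of that scale. Letting $\eps\to0$, we find that $\varphi(u,t)=0$ whenever $t>0$ and $|t-1|<c_0u$. Replacing $\gamma$ by $\gamma_{u_0}$ for a large $u_0$ proves the first identity.

For the second, let $u_j=1+j/J$, and let $\psi_j(t)$ be the entropy of $[Y_{u_j}]_t$ given all the increments $a_{u_i,u_{i+1}}$ with $j\le i<J$. We claim that $\psi_j(t)\ge\alpha(t-4C_0/J)$ for all $t>0$. This holds for $j=J$ by \eqref{E:lower}, and it is trivial for $t<4C_0/J$. The remaining cases follow from \eqref{E:interp} by downward induction on $j$. Now take $j=0$ and let $J\to\infty$.
\end{proof}

\section{From minimal entropy to linear structure}\label{sec:linear}

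Let $\gamma$ be as in Proposition \ref{P:steady}, and let $t_0\in(0,C_0]$ be the top exponent $\chi_1$ of $a_{1,2}$. We show that, within a cell, the values of $Y_u$ lie along a subspace of the form $\g\otimes W$.

\begin{proposition}\label{P:chart}
We have $\alpha=Dw$ for an integer $w$. There is $s\in(0,t_0/2)$ such that for each rational $u\in[1,2]$ the following holds after a refinement. There is a $w$--dimensional subspace $W_u\subset\R^N$, depending only on $[Y_u]_{t_0}$, such that any two values of $Y_u$ in the same cell differ by $\exp(x)$, where
$$\|x\|\lesssim\delta^{t_0}\qquad\text{and}\qquad\dist(x,\g\otimes W_u)\lesssim\delta^{t_0+s}.$$
\end{proposition}

We use the Balog--Szemer\'edi--Gowers theorem, Ruzsa's covering lemma and the Pl\"unnecke--Ruzsa inequality for covering numbers \cite{TV,He}, together with the following sum-product theorem.

\begin{theorem}[He {\cite[Theorem 5]{He}}]\label{th:He}
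Given $\kappa,\eps_0>0$, there are $\eps>0$ and $m\ge1$ such that the following holds for small $r>0$. Let $\mc P\subset\End(\g)$ lie in the ball of radius $r^{-\eps}$. Suppose that its covering number at each scale $r'\ge r$ is at least $r^\eps r'^{-\kappa}$, and that it is not contained in the $r^\eps$--neighborhood of a proper subalgebra. Then every element of norm at most $r^{\eps_0}$ is within $r$ of an element obtained by adding and multiplying at most $m$ elements of $\pm\mc P$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{P:chart}]
Fix a positive rational $\eps\le t_0/(10C_0)$, and consider $a=a_{u-\eps,u}$. Let $s=\chi_i-\chi_{i+1}$ be its largest gap. By \eqref{E:chi} we have $c_0\eps/D\le s\le t_0/5$. The lower bound does not depend on $u$, so it suffices to prove the statement with this $s$.

Let $Z=[Y_u]_{t_0}$, let $v$ be the coordinate of $Y_u$ in $Z$, and put $M=\delta^{-\alpha s}$. In this proof $|\cdot|$ denotes the covering number at scale $\delta^s$. By Proposition \ref{P:steady}, equality holds in \eqref{E:interp} for $t=t_0+\chi_i$. By Lemmas \ref{L:interp} and \ref{L:proj}, every subspace derived from copies of $F(a)$ has $e(E)=0$.

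\smallskip
\emph{Step 1: a family of projections.} Choose a nonzero derived subspace of least dimension, and let $E_0,E_1,\dots$ be this expression in disjoint sets of copies. By minimality, $E_{j+1}$ either meets $E_1+\dots+E_j$ trivially or is contained in it. In the second case the sum contains all $G$--translates of $E_{j+1}$, so it equals $\g$. Hence $\g=E_1\oplus\dots\oplus E_q$ for some $q\ge2$. By symmetry, any $q$ of the spaces $E_0,\dots,E_q$ form a direct sum. Let $\ba=(a_1,\dots,a_k)$ list all the copies involved.

Let $p_j$ be the projection onto $E_j$. It maps $E_0$ isomorphically onto $E_j$. With indices taken modulo $q$, put
$$p_j'=p_j-p_j\,(p_{j+1}|_{E_0})^{-1}p_{j+1}.$$
The kernel of $p_j'$ is $E_0+\sum_{j'\ne j,j+1}E_{j'}$. So the kernels of all the $p_j$ and $p_j'$ are derived subspaces of codimension $D/q$. Letting these maps act on each factor of $\g^N$, we get
\begin{equation}\label{E:tight}
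\HH([p_jv]_s\mid Z,\ba)=\HH([p_j'v]_s\mid Z,\ba)=\alpha s/q.
\end{equation}

We claim that the values of the rational map $p_1$ on $\mc F^k$ generate the algebra $\End(\g)$. The complex algebra $\mc R$ that they generate is normalized by $G$. As $\g_{\mathbb C}$ is irreducible and $G$ is connected, $\mc R$ has no radical and no nontrivial central idempotent. So $\g_{\mathbb C}=U\otimes U'$ and $\mc R=\End(U)$, and the adjoint representation is a tensor product accordingly. An irreducible representation of a simple complex Lie algebra has no nontrivial tensor decomposition. Since $p_1$ is not a scalar, $\dim U'=1$.

\smallskip
\emph{Step 2: small doubling.} Suppose that $\HH(\xi\mid\zeta)=b$, and that this entropy stays at least $b$ after conditioning on any event of probability bounded below. Then $\PP(\xi\mid\zeta)\approx\delta^b$ with high probability. Indeed, on the event $\PP(\xi\mid\zeta)\ge\delta^{b-\eta}$ the entropy is at most $b-\eta$. So this event is negligible for each $\eta>0$, and Markov's inequality gives the other bound.

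By Proposition \ref{P:steady} and Lemma \ref{L:proj}, this remark applies to \eqref{E:tight}, and to $[v]_s$ given $Z$ or given $(Z,\ba)$. So there is a set $V(Z)$ of cells $[v]_s$, each of conditional probability $\approx1/M$, with the following property. With high probability, $(Z,\ba)$ is such that some $V\subset V(Z)$ satisfies
$$|V|\approx M,\qquad|p_jV|,\ |p_j'V|\lesssim M^{1/q}\quad\text{for all }j.$$
These bounds pass to any subset of $V$ of size $\approx M$.

Fix $j$, and discard the fibers of $p_j$ in $V$ that have less than half the average size. The image of $V$ under $(p_j,p_{j+1})$ has size $\approx M^{2/q}$, and the differences $p_j'$ along it take $\lesssim M^{1/q}$ values. By Balog--Szemer\'edi--Gowers there is $V_j\subset p_jV$ with $|V_j|\approx|V_j+V_j|\approx M^{1/q}$. Replace $V$ by $V\cap p_j^{-1}V_j$, which still has size $\approx M$. After doing this for each $j$, we have a set $V_\ba\subset V(Z)$ that lies in $V_1+\dots+V_q$. Hence
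$$|V_\ba|\approx M,\qquad|V_\ba+V_\ba|\lesssim M,\qquad|V_\ba+p_1V_\ba|\lesssim M.$$

\smallskip
\emph{Step 3: invariance under all linear maps.} By near independence, with high probability $Z$ is such that the tuples $\ba$ to which Step 2 applies have $\beta_l^{\otimes k}$--measure $\gtrsim1$. Fix such a $Z$. Since $|V(Z)|\lesssim M$, Cauchy--Schwarz gives one set $H=V_{\ba_0}$ such that $|H\cap V_\ba|\approx M$ for all $\ba$ in a set $\mc A$ of measure $\gtrsim1$. By Ruzsa's lemma, $H$ is covered by $\lesssim1$ translates of $V_\ba-V_\ba$, and so is $p_1V_\ba$. Thus
\begin{equation}\label{E:stable}
|H+\theta H|\lesssim M
\end{equation}
for every $\theta$ in $\mc P=\{p_1(\ba):\ba\in\mc A\}$. Property \eqref{E:stable} says that $\theta H$ is covered by $\lesssim1$ translates of $H-H$. So, among maps of norm $\lesssim1$, it is preserved by boundedly many sums, differences and products.

We check the hypotheses of Theorem \ref{th:He} with $r=\delta^s$. The elements of $\mc P$ have norm $\lesssim1$. Some entry of $p_1$ is a nonconstant ratio of forms $P/P'$. Lemma \ref{L:generic}, applied to $P-\lambda P'$ for real $\lambda$, shows that the preimage of a ball of radius $r'\ge r$ has measure $\lesssim r'^{\kappa}$. So $\mc P$ has covering number $\gtrsim r'^{-\kappa}$. Finally, by Step 1 there are $D^2$ words in finitely many values of $p_1$ whose determinant is a nonzero rational function. By Lemma \ref{L:generic} this determinant is $\gtrsim1$ at some tuple of elements of $\mc A$. So for every proper subalgebra, some element of $\mc P$ is at distance $\gtrsim1$ from it.

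Theorem \ref{th:He} therefore applies for every $\eps_0$. Letting $\eps_0\to0$ slowly, we obtain \eqref{E:stable} for all $\theta$ in a ball $\mc B\subset\End(\g)$ of radius $\approx1$.

\smallskip
\emph{Step 4: the subspace.} For each $\theta\in\mc B$, a proportion $\gtrsim1$ of the pairs $v',v''\in H$ are such that $\theta(v'-v'')$ is within $O(\delta^s)$ of $2H-2H$. By Fubini, there are $v''\in H$ and $H'\subset H$ with $|H'|\approx M$ such that, for each $v'\in H'$, this holds for a proportion $\gtrsim1$ of the $\theta\in\mc B$.

View the elements of $\g\otimes\R^N$ as matrices with $D$ rows. Let $\mc M\subset\R^N$ be the symmetric convex hull of the $\delta^s$--ball and of the rows of all $v'-v''$ with $v'\in H'$. Choose $N$ of these generators with the largest determinant, and let $d_1,\dots,d_N\in H'-v''$ contain the rows among them. Then the convex body $\sum_j\mc Bd_j$, thickened by $\delta^s$, contains a multiple $\gtrsim1$ of $\mc M^D$. A linear map sends a subset of density $\gtrsim1$ in a convex body to a subset of density $\gtrsim1$ in its image. Therefore
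$$|\mc M^D|\lesssim|2NH-2NH|\lesssim M.$$

The event $[v]_s\in H'$ has probability $\gtrsim1$, and we refine to it. By John's theorem and a further refinement, $\mc M$ is comparable to a rectangular box with sides $\approx\delta^{r_j}$, for constants $r_j\in[0,s]$. Proposition \ref{P:steady} gives
$$\alpha r=\HH([v]_r\mid Z)\le D\sum_j\max(r-r_j,0)\qquad(0\le r\le s).$$
The right side is convex in $r$, vanishes at $0$, and is at most $\alpha s$ at $s$. So it equals $\alpha r$. Hence each $r_j$ is $0$ or $s$, and $\alpha=Dw$, where $w$ is the number of $j$ with $r_j=0$. Let $W_u$ be the span of the corresponding sides.
\end{proof}

\begin{lemma}\label{L:const}
After a refinement, $W_1$ and $W_2$ are both defined and $\dist(W_1,W_2)\lesssim\delta^{s/2}$.
\end{lemma}

\begin{proof}
Choose $J$ with $NDC_0/J\le s/10$, and apply Proposition \ref{P:chart} in turn at the times $1+j/J$. Let $u<u'$ be consecutive times. Put $a=a_{u,u'}$, $Z=[Y_u]_{t_0}$ and $Z'=[Y_{u'}]_{t_0}$. Suppose that $\dist(W_u,W_{u'})\ge\delta^{s/2}$ with probability bounded below, and refine to this event.

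The map $\Ad(a)$ preserves every subspace $\g\otimes W$ and distorts lengths by a factor $\lesssim\delta^{-s/10}$. So, given $(a,Z,Z')$, the displacement between two values of $Y_{u'}$ is at distance $\lesssim\delta^{t_0+0.9s}$ from both $\g\otimes W_u$ and $\g\otimes W_{u'}$. This confines $D$ of its coordinates in $\g\otimes W_{u'}$ to size $\lesssim\delta^{t_0+0.4s}$. Hence
$$\HH([Y_{u'}]_{t_0+0.9s}\mid a,Z,Z')\le0.9s\alpha-0.4sD.$$
But $\II(a;\gamma_{u'})=0$ and $\HH(Z\mid a,Z')\le NDC_0/J$, so the left side is at least $0.9s\alpha-0.1s$. This contradiction shows that consecutive subspaces are $\delta^{s/2}$--close with high probability.
\end{proof}

\section{From linear structure to full dimension}\label{sec:dimension}

Give $\R^N$ the coordinatewise product. Its subalgebras, with or without unit, are the finitely many subspaces defined by equations of the forms $\omega_i=0$ and $\omega_i=\omega_j$. The Lie algebra generated by $\g\otimes W$ is $\g\otimes A$, where $A$ is the subalgebra generated by $W$. We show that minimal entropy forces $W$ to be close to a subalgebra.

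\begin{proposition}\label{P:alt}
If $\alpha<ND$, then there are $\eta>0$ and an admissible $\gamma$ for which one of the following holds.
\begin{enumerate}
\item For some $i$, the point $\gamma y_i$ lies in a deterministic ball of radius $\delta^\eta$.
\item For some $i\ne j$ we have $(\gamma y_i,\gamma y_j)=(h\Lambda,hz\Lambda)$, where $\|h\|\lesssim1$ and $z$ is within $\delta^\eta$ of a deterministic $z_0\in G$ with $\|z_0\|\lesssim1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We keep the notation of Section \ref{sec:linear}. Let $a=a_{1,2}$, and let $m$ be the multiplicity of its top exponent $t_0$. Let $F(a)$ be the corresponding $m$--dimensional subspace, which consists of nilpotent elements. Subdivide the cells $Z=[Y_1]_{t_0}$ so that they have diameter at most $1/\|a\|$.

Refine so that, for each subalgebra, the largest distance to it from a unit vector of $W_2$ is either always $\gtrsim1$ or always at most a fixed positive power of $\delta$. The subalgebras of the second kind are closed under intersection. Let $A$ be the smallest one. Choose $\eta>0$ smaller than its exponent, than $s/2$, and than $\chi_m-\chi_{m+1}$.

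\smallskip
\emph{A chain of resamplings.} Let $k=ND^2$, and let $\gamma^0$ have the law of $\gamma_2$. Given $\gamma^{j-1}$, draw $a_j$ from the law of $a$ conditioned on $\gamma_2=\gamma^{j-1}$. Then draw $\gamma^j$ from the law of $\gamma_2$ conditioned on $a=a_j$ and on $Z=[a_j\gamma^{j-1}y]_{t_0}$. Both $(a_j,\gamma^{j-1})$ and $(a_j,\gamma^j)$ have the law of $(a,\gamma_2)$. Put $Y^j=\gamma^jy$, $F_j=F(a_j)$ and $\ba=(a_1,\dots,a_k)$. Outside an event of probability $o(1)$, the law of $\ba$ is $\lesssim$ the uniform measure, so Lemma \ref{L:generic} applies to it.

Let $W\subset A$ be the orthogonal projection of $W_2(\gamma^0)$. By Lemma \ref{L:const}, all the subspaces $W_1$ and $W_2$ that occur along the chain are within $\delta^\eta$ of $W$. Write $a_jY^j=\exp(v_j)a_jY^{j-1}$. Then $Y^j=\exp(\Ad(a_j^{-1})v_j)Y^{j-1}$. By Proposition \ref{P:chart}, the vector $\Ad(a_j^{-1})v_j$ is bounded, and it is at distance $\lesssim\delta^\eta$ from its projection $x_j\in F_j\otimes W$. Thus
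\begin{equation}\label{E:chain}
d\big(Y^k,\Phi(x)Y^0\big)\lesssim\delta^\eta,\qquad\text{where }\Phi(x)=\exp(x_k)\cdots\exp(x_1).
\end{equation}
The polynomial map $\Phi$ takes values in the connected subgroup $G_A<G^N$ with Lie algebra $\g\otimes A$.

Given the past and $a_j$, the cell $[v_j]_{t_0+\eta}$ has entropy $Dw\eta$, by the second identity of Proposition \ref{P:steady}. The cell $[x_j]_\eta$ determines the components of $v_j$ in the $m$ most expanded directions at that scale. The other components carry entropy at most $(D-m)w\eta$. So $[x_j]_\eta$ has conditional entropy $mw\eta$. Each $a_j$ has mutual information $\II(a;\gamma_2)=0$ with its past, so the chain rule gives
\begin{equation}\label{E:fullx}
\HH([x]_\eta\mid\gamma^0,\ba)=kmw\eta.
\end{equation}
This is the largest possible value on the domain of $\Phi$.

\smallskip
\emph{The chain fills $G_A$.} Split the $F_j$ into $ND$ blocks of $D$ consecutive terms. Suppose that each block spans $\g$, which is a nonempty Zariski open condition, and that $W$ generates $A$. Then the exponentials from any one block generate $G_A$. So each block strictly increases the dimension of the Zariski closure of the set of products, until this closure contains $G_A$. Hence $\Phi$ is a submersion onto $G_A$ at some point.

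The supremum of the Jacobian of $\Phi$ over the unit ball is a continuous semialgebraic function of $(F_1,\dots,F_k,W)$. By the \L ojasiewicz inequality, Lemma \ref{L:generic} and the minimality of $A$, it is $\gtrsim1$ with high probability. Fix a small $\tau>0$. The set on which the Jacobian is less than $\delta^\tau$ then meets a proportion $\lesssim\delta^{c\tau}$ of the cells $[x]_\eta$. By \eqref{E:fullx}, $x$ avoids it with high probability. On the rest of the domain, the implicit function theorem on cubes of side $\delta^{C\tau}$ shows that the preimage of a $\delta^\eta$--ball meets a proportion $\lesssim\delta^{\eta D\dim A-C'\tau}$ of the cells. Letting $\tau\to0$ gives $\HH([\Phi(x)]_\eta\mid\gamma^0,\ba)\ge\eta D\dim A$.

The orbit map at $Y^0$ has multiplicity $\lesssim1$ on bounded sets. So by \eqref{E:chain},
$$\eta Dw=\HH([Y^k]_\eta)\ge\HH([Y^k]_\eta\mid\gamma^0)\ge\eta D\dim A\ge\eta Dw.$$
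Therefore $\dim A=w<N$ and $\II([Y^k]_\eta;\gamma^0)=0$. In particular, a variable has entropy zero if it is determined up to $\lesssim1$ choices by $[Y^k]_\eta$ and also by $\gamma^0$.

If $A\subset\{\omega_i=0\}$, then by \eqref{E:chain} the cell $[Y^k_i]_\eta$ is such a variable. Otherwise $A\subset\{\omega_i=\omega_j\}$ for some $i\ne j$. Then $[h_i^{-1}h_j]_\eta$ is such a variable, where $h_i,h_j\in G$ are representatives of $Y^k_i,Y^k_j$ of least norm. A variable of entropy zero takes some value with probability $\gtrsim1$. Refining $\gamma^k$ to this value, and decreasing $\eta$, gives (1) or (2).
\end{proof}

\begin{lemma}\label{L:case1}
Alternative (1) cannot occur.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of $\gamma\in B_n$ that send $y_i$ into the given ball, and let $l=\lfloor T\rfloor$. By \eqref{E:sub} and Cauchy--Schwarz,
$$\beta_n(\Omega)^2\lesssim\iint\beta_{n-l}\{g:d(gby_i,gb'y_i)\le2\delta^\eta\}\,d\beta_l(b)\,d\beta_l(b').$$
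By Lemma \ref{L:comm} and the growth gap, the pairs with $by_i=b'y_i$ have measure at most $Ce^{-cl}$. For the other pairs, the integrand is $\lesssim\delta^{\eta s_0}$ by Lemma \ref{L:two}. This contradicts $\beta_n(\Omega)\gtrsim1$.
\end{proof}

For a single point there is no alternative (2). Applying what we have proved to $y_i$ alone, we find that every admissible $\gamma$ satisfies
\begin{equation}\label{E:one}
\HH([\gamma y_i]_t)=Dt\qquad(t>0).
\end{equation}

\begin{lemma}\label{L:case2}
Alternative (2) cannot occur.
\end{lemma}

\begin{proof}
Let $\Omega\subset B_n$ be the set of elements satisfying (2), so that $\beta_n(\Omega)\gtrsim1$. Let $l=\lfloor\eps T\rfloor$ for a small $\eps>0$. The constants below do not depend on $\eps$. By \eqref{E:sub}, Cauchy--Schwarz and \eqref{E:discrete}, there are $a,a'\in B_l$ and $\Omega'\subset B_{n-l}$ such that
$$\beta_{n-l}(\Omega')\gtrsim1,\qquad a\Omega'\cup a'\Omega'\subset\Omega,\qquad\|g\|\ge e^{cl}\ \text{ for }g=a'a^{-1}.$$
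For $\gamma'\in\Omega'$, let $(h,z)$ and $(h',z')$ be the data of $a\gamma'$ and $a'\gamma'$. Then there are $\lambda,\tilde\lambda\in\Lambda$ of norm at most $e^{Cl}$ with
$$gh=h'\lambda\qquad\text{and}\qquad\lambda z=z'\tilde\lambda.$$
Fix one such pair $(\lambda_0,\tilde\lambda_0)$. For every pair put $\mu=\lambda_0^{-1}\lambda$ and $\tilde\mu=\tilde\lambda_0^{-1}\tilde\lambda$, so that
\begin{equation}\label{E:almost}
\|\mu z_0-z_0\tilde\mu\|\le e^{Cl}\delta^\eta.
\end{equation}

We claim that the group $\Delta$ generated by all the $\mu$ is a lattice. Let $U\subset G$ be the ball of radius $e^{-C_0l}$. By \eqref{E:one}, the set $aU\Omega'y_i$ has volume $\gtrsim1$. Its points are represented by the elements $(aua^{-1})h$ with $u\in U$, and
$$g\,(aua^{-1})h=(a'ua'^{-1})h'\lambda.$$
The elements $(aua^{-1})h$ and $(a'ua'^{-1})h'$ lie in a norm ball $\mc K$ of radius $\lesssim1$. So the subsets $\mc K\Delta$ and $\mc K\lambda_0\Delta$ of $G/\Delta$ are $K$--invariant and have volume $\lesssim1$, while $g\mc K\Delta\cap\mc K\lambda_0\Delta$ has volume $\gtrsim1$. By \eqref{E:decay}, $L^2(G/\Delta)$ has an invariant vector for large $T$. This proves the claim, and $\Delta$ is Zariski dense by Borel's theorem.

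By \eqref{E:almost}, Cramer's rule and Liouville's inequality, the linear equations $\mu z=z\tilde\mu$ have a common solution $z_1\in\End(\g)$ within $e^{Cl}\delta^\eta$ of $z_0$. For small $\eps$ it is invertible. For any other solution $z$, the matrix $zz_1^{-1}$ commutes with $\Delta$, so the solutions form a line. By Cramer's rule, this line contains a nonzero matrix over $\mc O$ whose entries have conjugates at most $e^{Cl}$. Moreover $z_1^{-1}\Delta z_1\subset G$, so $z_1$ normalizes $G$ and is a scalar multiple of an automorphism of $\g$. As $z_0^{-1}z_1$ is close to the identity, we may rescale $z_1$ so that it lies in $G$. Thus $z_1\in\mc Z_{Cl}$ and $\|z_1-z_0\|\le e^{Cl}\delta^\eta$.

It follows that each $\gamma\in\Omega$ satisfies $d(\gamma y_j,\gamma x')\le e^{Cl}\delta^\eta$ for some $x'\in g_i\Lambda z_1\Lambda/\Lambda$. None of these points equals $y_j$, because $y_i$ and $y_j$ are incommensurable. By \eqref{E:hecke} and Lemma \ref{L:two}, we get $\beta_n(\Omega)\le e^{Cl}\delta^{\eta s_0}$. This is a contradiction for small $\eps$.
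\end{proof}

\begin{proof}[Proof of Proposition \ref{P:full}]
We have shown that $\alpha=ND$. The bound on the height follows from Lemma \ref{L:two}. Suppose that the second bound fails. Then, for a sequence $\delta=e^{-T}\to0$ and for $n$ as large as we like, the elements that violate it have measure $\gtrsim1$. A uniformly random one is admissible. Its images $\gamma y$ are covered by $\delta^{-ND+\eps}$ balls of radius $2\delta$. So $\alpha\le ND-\eps$, a contradiction.
\end{proof}

\section{From full dimension to absolute continuity}\label{sec:L2}

The constants in Proposition \ref{P:full} depend on $N$. This dependence now disappears, because neither $Q_l$ nor the spectral gap depends on $N$.

\begin{proof}[Proof of Theorem \ref{th:L2}]
Tightness follows from Lemma \ref{L:two}. The diagonal action of $G$ on $X^N$ is ergodic, by the Howe--Moore theorem. By Lemmas \ref{L:sub} and \ref{L:gap} we can fix $l$, independently of $N$, such that
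\begin{equation}\label{E:L2}
Q_l\|\beta_l*\phi\|_2\le Q_l+\tfrac12\|\phi\|_2
\end{equation}
for every $\phi\ge0$ on $X^N$ with integral at most one. We prove the theorem with $L=2Q_l$.

Choose $\eps\in(0,1)$ with $e^{2C_0l\eps}<2$. Let $j$ be large, put $\delta=e^{-2C_0jl}$, and let $n$ be large in terms of $\delta$. Let $\Omega_j\subset B_{n-jl}$ be the set of elements that satisfy the conclusion of Proposition \ref{P:full}. To each $\gamma\in\Omega_j$ attach the normalized volume $m_\gamma$ on the ball of radius $\delta/2$ about $\gamma y$.

For $i=j,\dots,1$ put $\Omega_{i-1}=B_l\Omega_i$. Write each element of $\Omega_{i-1}$ in one chosen way as $a\gamma$ with $a\in B_l$ and $\gamma\in\Omega_i$, and put $m_{a\gamma}=a_*m_\gamma$. Let $\phi_i$ be the density of $\sum_{\gamma\in\Omega_i}m_\gamma/\#B_{n-il}$. Then
$$\int\phi_i\le1,\qquad\phi_j\le C\delta^{-\eps},\qquad\phi_{i-1}\le Q_l\,\beta_l*\phi_i.$$
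Iterating \eqref{E:L2} gives $\|\phi_0\|_2\le2Q_l+C2^{-j}\delta^{-\eps}$, and the last term tends to zero as $j\to\infty$.

For $\gamma\in\Omega_0$, the measure $m_\gamma$ is supported within $\delta^{1/2}$ of $\gamma y$. The set $B_n\setminus\Omega_0$ lies in $B_{jl}(B_{n-jl}\setminus\Omega_j)$, so it has measure at most $Q_{jl}\delta^c$, which also tends to zero. Thus every limit point of $\beta_n*\delta_y$ is a weak limit of densities of norm at most $2Q_l+o(1)$.
\end{proof}

\section{From absolute continuity to equidistribution}\label{sec:equi}

We need one geometric fact: the symmetric space $G/K$ has finite Nagata dimension \cite{LS}. This means that there are constants $m_0$ and $C$ with the following property. For each $r>0$, the space has a partition into sets of diameter at most $Cr$ such that any set of diameter at most $r$ meets at most $m_0$ of them.

\begin{lemma}\label{L:cut}
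There is $C_1$ such that the following holds for all $n,k\ge1$. Let $\mathbb B=\{b\in\Gamma:\|b\|\le e^{C_1k}\}$. Then $B_{n+k}$ is a disjoint union of sets $t_iE_i$, where the $t_i\in B_n$ are distinct,
$$E_i=P_iB_k\setminus P_i'B_k,\qquad E_i,P_i,P_i'\subset\mathbb B,$$
and $\sum_i(\#P_i+\#P_i')\le m_0\,\#B_n$.
\end{lemma}

\begin{proof}
Pull back a partition of $G/K$ with $r$ a large multiple of $k$. This splits $B_n$ into nonempty sets $U_1,U_2,\dots$ such that each $tB_{2k}$ meets at most $m_0$ of them, and such that $\|t^{-1}t'\|\le e^{Ck}$ for $t,t'\in U_i$. Let $U_i'$ be the set of $t\in U_1\cup\dots\cup U_{i-1}$ for which $tB_{2k}$ meets $U_i$. The sets $U_iB_k\setminus U_i'B_k$ partition $B_nB_k=B_{n+k}$, and each $t\in B_n$ belongs to $U_i\cup U_i'$ for at most $m_0$ indices $i$. Choose $t_i\in U_i$, and put $P_i=t_i^{-1}U_i$ and $P_i'=t_i^{-1}U_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
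We may assume that $|f|\le1$ and $\int f\,d\nu=0$. Since $\Gamma$ is not amenable,
\begin{equation}\label{E:expand}
\#B_{n+1}\ge(1+c)\,\#B_n.
\end{equation}
Spheres are symmetric, so it suffices to show that $\int f(\gamma x)\,d\beta_n(\gamma)\to0$. By \eqref{E:expand} and the hypothesis on $x$, the group $\Gamma(x)$ has infinite index. Hence $\Gamma x$ is infinite.

Fix $k$, and let $\mathbb B$ be as in Lemma \ref{L:cut}, so that $\#\mathbb B\le e^{Ck}$. The points $bx$ and $b'x$ are commensurable exactly when $b^{-1}b'\in\Gamma(x)$. So we can split $\mathbb B$ into $m=e^{o(k)}$ nonempty sets $\mathbb B_1,\dots,\mathbb B_m$ such that Theorem \ref{th:L2} applies to each tuple $(bx)_{b\in\mathbb B_j}$.

Say that $E\subset\mathbb B$ has a \emph{description of length} $\ell$ if $E=PB_k\setminus P'B_k$ with $P,P'\subset\mathbb B$ and $\#P+\#P'=\ell$. There are at most $(2\#\mathbb B)^\ell$ such sets. Let $\mc E_j\subset X^{\mathbb B_j}$ be the closed set of tuples $(z_b)$ such that, for some $\ell\ge1$ and some $E$ that has a description of length $\ell$ and meets $\mathbb B_j$,
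$$\Big|\sum_{b\in E\cap\mathbb B_j}f(z_b)\Big|\ge\big(C_2k\ell\,\#(E\cap\mathbb B_j)\big)^{1/2}.$$
For a large constant $C_2$, Hoeffding's inequality bounds the Haar measure of $\mc E_j$ by
$$\sum_{\ell\ge1}2\,(2\#\mathbb B)^\ell e^{-C_2k\ell/2}\le(\#\mathbb B)^{-4}.$$
Call $t\in B_n$ \emph{bad} if $(tbx)_{b\in\mathbb B_j}\in\mc E_j$ for some $j$. By Theorem \ref{th:L2} and Cauchy--Schwarz,
$$\limsup_{n\to\infty}\beta_n\{t\text{ bad}\}\le mL(\#\mathbb B)^{-2}\le L/\#\mathbb B.$$

Now sum $f(\gamma x)$ over the pieces $t_iE_i$ of $B_{n+k}$, and put $\ell_i=\#P_i+\#P_i'$. The pieces with $t_i$ bad contain at most $(L+o(1))\#B_n$ elements in all. By Cauchy--Schwarz, the other pieces contribute at most
$$\sum_{i,j}\big(C_2k\ell_i\,\#(E_i\cap\mathbb B_j)\big)^{1/2}\le\big(C_2km\,m_0\,\#B_n\,\#B_{n+k}\big)^{1/2}.$$
Dividing by $\#B_{n+k}$ and using \eqref{E:expand}, we obtain
$$\limsup_{n\to\infty}\Big|\int f(\gamma x)\,d\beta_n(\gamma)\Big|\le\frac{L}{(1+c)^k}+\Big(\frac{C_2km\,m_0}{(1+c)^k}\Big)^{1/2}.$$
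Since $m=e^{o(k)}$, the right side tends to zero as $k\to\infty$.
\end{proof}

\section{Division algebras and $\SL_d(\Z)$}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{th:main}]
The group $G=\SL_p(\R)$ has trivial center and rank $p-1\ge2$. Let $\Delta<\Gamma$ be a subgroup that is not Zariski dense. We claim that
\begin{equation}\label{E:poly}
\#\{\gamma\in\Delta:\|\gamma\|\le R\}\le C(\log2R)^p,
\end{equation}
where $C$ does not depend on $\Delta$.

Intersecting with a fixed neat subgroup of finite index in $\Gamma_{\mc D}$, we may assume that $\Delta$ is torsion free and has connected Zariski closure. Since $p$ is prime, every proper connected $\Q$--subgroup of $\SL_1(\mc D)$ is a torus; see \cite{GG} or \cite[Lemma 3.1]{BGL}. So $\Delta$ can be diagonalized over $\mathbb C$, and the logarithms of the moduli of the eigenvalues define a homomorphism $\Delta\to\R^p$. The characteristic polynomials have integer coefficients, and only finitely many such polynomials have all their roots of modulus at most $2$. With Kronecker's theorem, this shows that nontrivial elements are mapped outside a ball about the origin whose radius depends only on $p$. This proves \eqref{E:poly}.

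By \eqref{E:poly}, any coset of $\Delta$ meets $B_n$ in at most $Cn^p$ elements. The group $\Gamma$ has exponential growth by the Tits alternative, so $(\Gamma,S)$ has a growth gap. If $\Gamma x$ is infinite, then \eqref{E:poly} applies to $\Gamma(x)$ by Lemma \ref{L:comm}. We conclude by Theorem \ref{th:general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:SL}]
When $d$ is even we have $S=-S$, so we may pass to $\mathrm{PSL}_d$. The hypothesis on $x$ says that $\Gamma(x)$ is trivial there. It remains to check the growth gap.

Let $G_R=\{g\in\SL_d(\R):\|g^{\pm1}\|\le R\}$. Both the volume of $G_R$ and $\#(\Gamma\cap G_R)$ equal $R^{b+o(1)}$, for some $b>0$ \cite{GW}. Gorodnik--Nevo \cite[Theorem 1.6]{GN} give $\sigma>0$ such that an absolutely irreducible proper $\Q$--subvariety of $\SL_d$ contains $O(R^{b-\sigma})$ points of $\Gamma\cap G_R$, with a constant depending only on its degree. A subgroup $\Delta$ that is not Zariski dense either has bounded order, or normalizes a nonzero proper rational subalgebra of $\g$. So each of its cosets is covered by boundedly many such subvarieties of bounded degree. Since $B_n\subset G_{R^n}$, we get
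$$\#(B_n\cap g\Delta)\le CR^{(b-\sigma)n}.$$

By positivity, the norm of convolution by $\mathbf 1_S$ on $\ell^2(\Gamma)$ is at most a constant times the norm of convolution by $\mathbf 1_{G_{CR}}$ on $L^2(G)$. By the Kunze--Stein inequality \cite{Co2}, the latter is at most $R^{b/2+o(1)}$. Cauchy--Schwarz then gives
$$(\#S)^n=\|\mathbf 1_S^{*n}\|_1\le(\#B_n)^{1/2}R^{(b/2+o(1))n},$$
where $o(1)\to0$ as $R\to\infty$, uniformly in $n$. So $\#B_n\ge R^{(b-\sigma/2)n}$ for large $R$, which proves the growth gap.
\end{proof}

\end{document}
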